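# Unique roots in dimension four: factorization and cancellation of 2-knots and homology 4-spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Knots in $S^3$ factor uniquely into primes, and knots of dimension at least three do not. We treat the remaining dimension. We prove that the monoid of 2-knots modulo s-concordance embeds in a free commutative monoid. In particular, if $K\#J$ is isotopic to $K'\#J$, then $K$ and $K'$ are s-concordant. No hypothesis on the knot groups is needed. The same proof gives a Kneser–Milnor theorem for spin rational homology 4-spheres.

## 1. Introduction

Hog-Angeloni and Matveev [HM] compress a 3-manifold along spheres, discs and annuli as long as possible, and prove that the result, its *root*, is unique. The models for such statements are the Kneser–Milnor theorem and Schubert's unique factorization of classical knots [S]. We ask whether these two theorems survive in dimension four.

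**Previous results.** For $n\ge3$, every $n$-knot is a finite sum of irreducible knots (Dunwoody–Fenn [DF]), but factorization is not unique (Kearton [Ke], Bayer [Ba], Bayer–Hillman–Kearton [BHK]). For $n=2$, Hillman [Hi, Ch. 14] records that essentially nothing is known about uniqueness. I know of no later general uniqueness or cancellation theorem.

For closed 4-manifolds, uniqueness and cancellation fail in general; see [B+]. Kreck, Lück and Teichner [KLT] obtained prime decompositions after adding copies of $S^2\times S^2$. Khan [Kh] proved that connected sum decompositions are homotopy invariant up to h-cobordism when the summands have good fundamental groups in Freedman's sense.

**New results.** A 2-knot is an oriented locally flat 2-sphere in $S^4$. Two 2-knots are *s-concordant*, written $K\sim K'$, if their exteriors are topologically s-cobordant relative to the boundary $S^1\times S^2$. For $n$-knots with $n\ge3$, the corresponding relation is isotopy. For 2-knots it is isotopy whenever the knot group is good, for example elementary amenable [FQ, 7.1A].

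An *ideal 2-knot*, defined in §2, is a knot exterior on which some surgeries remain to be done. The surgeries are specified by homotopy classes of spheres.

**Theorem A.** *The monoid of ideal 2-knots is a free commutative monoid. The natural map from 2-knots to ideal 2-knots respects connected sum. Two 2-knots have the same image if and only if they are s-concordant.*

Thus every 2-knot has a unique root: a finite multiset of ideal primes, which is additive and is a complete invariant of s-concordance.

The following consequences involve only ordinary knots. Call a nontrivial 2-knot with meridian $t$ *group-prime* if its group is not an amalgam $A*_{\langle t\rangle}B$ with $A,B\ne\langle t\rangle$.

**Theorem B.**

1. *If $K\#J\sim K'\#J$, then $K\sim K'$. If moreover the group of $K$ is good, then $K$ and $K'$ are isotopic.*
2. *If $\#^nK\sim\#^nK'$ for some $n\ge1$, then $K\sim K'$.*
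3. *Suppose $K_1\#\cdots\#K_p\sim J_1\#\cdots\#J_q$ with every $K_i$ group-prime. Then the $K_i$ can be divided into $q$ possibly empty families whose sums are s-concordant to $J_1,\dots,J_q$.*
4. *For smooth knots, the first assertion of (1) also holds for smooth s-concordance.*

An amalgam as above splits the commutator subgroup as a free product. So (3) covers all sums of knots with freely indecomposable commutator subgroups.

**Theorem C.** *Theorem A and Theorem B(1)–(3) hold for closed oriented topological rational homology 4-spheres that admit a spin structure. Here s-cobordism replaces s-concordance, homeomorphism replaces isotopy, and free products replace amalgams. Theorem B(4) holds for smooth $\mathbb Z/2$-homology 4-spheres.*

There are two things I do not prove. One is that s-concordance can be replaced by isotopy for arbitrary groups. The other is that every ideal prime factor of a knot is an ordinary knot; this does hold when the group of the factor is good (Lemma 2). Theorem A uses disc embedding only for the groups $1$ and $\mathbb Z$.

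**Method.** The innermost-circle arguments of [HM] are unavailable here. Instead we construct an operation that deletes a factor of the fundamental group. Surgery on loops kills the factor, but creates a hyperbolic summand in $\pi_2$. The main step, Proposition 4, shows that the result of removing this summand depends only on the loops. This operation gives a common refinement of any two decompositions.

## 2. Ideal blocks

Manifolds are compact, oriented and topological unless stated otherwise. We use the foundational results of [FQ, Ch. 8–9] on normal bundles, transversality, isotopy of circles and 5-dimensional handle decompositions. We treat two cases together:

- **(K)** $O=S^1\times D^3$ and $C=\pi_1O=\langle t\rangle$.
- **(M)** $O=\mathrm{pt}\times D^4$ and $C=1$.

A *block* is a connected 4-manifold $X$ with $w_2=0$ and an identification $\partial X=\partial O$. In case (K) we require that $t$ normally generate $\pi_1X$ and that $H_1X\cong\mathbb Z$. In case (M) we require that $H_1X$ be finite. In both cases there is a unique retraction $r:\pi_1X\to C$. Base points lie on the boundary, and homeomorphisms of blocks fix the boundary.

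A block is *honest* if $b_2=0$. By Freedman's theorem, the honest blocks in case (K) are the 2-knot exteriors. In case (M) they are the punctured manifolds of Theorem C.

To form $X+Y$, remove two open balls from the disc factor of $O$ and glue in $X$ and $Y$. Equivalently, glue $X$ to $Y$ along $S^1\times D^2$, respectively $D^3$. This operation is commutative and associative, has neutral element $O$, and corresponds to connected sum. We have
$$\pi_1(X+Y)=\pi_1X*_C\pi_1Y.$$

Let $\lambda$ be the equivariant intersection form on $\pi_2$, with $\lambda(px,qy)=p\lambda(x,y)\bar q$. By Mayer–Vietoris, $\pi_2(X+Y)$ is the orthogonal sum of the modules induced from $\pi_2X$ and $\pi_2Y$.

A tuple $a=(a_i)$ is *isotropic* if all $\lambda(a_i,a_j)$ vanish. A *hyperbolic system* is a pair $(a,b)$ of isotropic tuples with $\lambda(a_i,b_j)=\delta_{ij}$.

**Definition.** An *ideal block* is a pair $(X,a)$, where $X$ is a block and $a$ is a tuple in $\pi_2X$ of length $b_2(X)/2$ that is half of a hyperbolic system.

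Sums are formed by concatenating tuples. Let $E=O\#(S^2\times S^2)$, with standard classes $e,f$, and regard it as the ideal block $(E,e)$.

An *equivalence* $(X,a)\sim(X',a')$ is a homeomorphism $X+kE\to X'+k'E$ that matches the distinguished tuples up to order. When the two fundamental groups are identified and some equivalence induces the identity on them, we write $\approx$.

The equivalence classes form a commutative monoid $\mathcal I$. In case (K) its elements are the *ideal 2-knots*. Honest blocks are ideal blocks with the empty tuple.

An ideal block is spin and has signature zero, so its Kirby–Siebenmann invariant vanishes. It therefore becomes smoothable after adding copies of $E$ [FQ, 8.6, 10.2].

Call a square matrix over $\mathbb Z\pi$ *simple* if it is invertible and is trivial in $\mathrm{Wh}(\pi)$. The rest of this section uses standard techniques of [CS] and [HK].

**Lemma 1.** *Let $(X,a)$ be an ideal block, and let $a'$ be an isotropic tuple such that the matrix $\lambda(a_i,a'_j)$ is simple. Then $(X,a')$ is an ideal block and $(X,a)\approx(X,a')$.*

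*Proof.* Call an isometry of $\pi_2$ *realizable* if, after adding copies of $E$ and extending by the identity, it is induced by a homeomorphism acting trivially on $\pi_1$. For an isotropic pair $(u,y)$ put
$$T_{u,y}(z)=z+\lambda(z,u)y-\lambda(z,y)u .$$
Let $e,f$ belong to a new copy of $E$, and let $y\in\pi_2X$ be isotropic. Cappell and Shaneson [CS, Theorem 1.5] prove that $T_{e,y}$ and $T_{f,y}$ are realizable. Their hypotheses hold because $X$ is spin and stably smoothable, and because $\lambda(y,y)=0$ forces the self-intersection number to vanish in an oriented manifold.

The maps $(e,f)\mapsto(f,e)$ and $(e,f)\mapsto\pm(ge,gf)$, for $g\in\pi_1X$, are also realizable. Use symmetries of $S^2\times S^2$, and drag this summand around a loop.

Let $(u,v)$ be a hyperbolic pair in $\pi_2X$. The product $T_{f,u}T_{e,v}T_{f,u}$ sends $(e,f)$ to $(u,v)$ and fixes everything orthogonal to these four classes. Conjugating by it realizes:

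- the interchange of $u$ and $v$;
- multiplication of $u$ and $v$ by $\pm g$;
- the map $T_{u,y}$, for isotropic $y$ orthogonal to $u$ and $v$.

If $(a,b)$ is a hyperbolic system and $i\ne j$, then $T_{b_i,ca_j}$ replaces $a_i$ by $a_i+ca_j$ and fixes the other $a_k$.

Now append classes $e$ to $a$, and their duals $f$ to $a'$, until the pairing matrix is a product of elementary matrices and diagonal matrices with entries $\pm g$. The operations above change $a$ so that $(a,a')$ is a hyperbolic system. Interchange $a$ and $a'$, and then replace the appended classes $f$ by $e$. ∎

In particular, changing $a$ by elements of the radical of $\lambda$ does not change its class, since the old and new tuples have a common dual. So we may specify tuples in
$$\Pi(X)=\pi_2X/\operatorname{rad}\lambda .$$

**Lemma 2.** *An ideal block with good fundamental group is equivalent to an honest block. An ideal block with group $C$ is equivalent to $O$.*

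*Proof.* The sphere embedding theorem [FQ, PRT] represents the $a_i$ by disjoint framed embedded spheres with geometric duals. Surgery on them gives an honest block $Y$ with the same group. The reverse surgeries are on null-homotopic circles, and $X$ is spin. Hence $X\cong Y+mE$, with $a_i$ corresponding to $\pm g_ie_i$. By Lemma 1, $(X,a)\sim Y$.

If the group is $C$, then $Y\cong O$ by the topological Poincaré conjecture or the unknotting theorem [FQ, 11.7A]. The homeomorphism can be chosen to fix the boundary, since every homeomorphism of $\partial O$ extends over $O$. ∎

**Proposition 3.** *Honest blocks $X_0,X_1$ are equivalent if and only if they are s-cobordant relative to the boundary.*

*Proof.* An s-cobordism has a handle decomposition with $k$ 2-handles and $k$ 3-handles. This part of the proof of [FQ, 7.1A] works for all groups. The middle level is spin, so it is homeomorphic to both $X_0+kE$ and $X_1+kE$. The two tuples of classes $e$ are the belt spheres of the 2-handles and the attaching spheres of the 3-handles. Their pairing matrix is simple, so Lemma 1 applies.

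Conversely, take an equivalence $X_0+kE\to X_1+kE$ and compose it with the interchanges $e_i\leftrightarrow f_i$. Use it to glue the two cobordisms $(X_j\times I)\,\natural\,k(S^2\times D^3)$, in each of which the classes $e_i$ bound 3-balls. The result has $k$ trivially attached 2-handles and $k$ 3-handles, with identity incidence matrix. It is an s-cobordism. ∎

## 3. Frames

Let $Y$ be a block with group $A$, let $D\le C$, and put $R=\mathbb ZD\subset\mathbb ZA$. The ring $R$ is a commutative domain of global dimension at most two. Finitely generated projective $R$-modules are free, and $\mathrm{Wh}(D)=0$. The ring $\mathbb ZA$ is free over $R$ on each side.

Suppose that $\Pi=\Pi(Y)$ contains an isotropic tuple $s$ of length $n$ and a hyperbolic system $(a,b)$ of length $m$ orthogonal to $s$. Suppose also that $b_2(Y)=2m+2n$.

**Definition.** A *frame* for $s$ is the $R$-span $H\subset\Pi$ of a hyperbolic system $(u,v)$ of length $n$, subject to two conditions:

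- $H$ contains every $s_j$;
- some $n\times n$ minor of the coordinate matrix of $s$ is nonzero, and in case (K) has odd augmentation.

The $\mathbb ZA$-span $H_A\cong\mathbb ZA\otimes_RH$ is an orthogonal summand of $\Pi$. Write $x^H$ for the projection of $x$ to $H_A^\perp$.

**Proposition 4.** *If $H$ is a frame with basis $(u,v)$, then $(Y,(a^H,u))$ is an ideal block. If $H'$ is another frame for $s$, with basis $(u',v')$, then*
$$(Y,(a^H,u))\approx(Y,(a^{H'},u')).$$

*Proof.* **Step 1: a submodule common to all frames.** Put
$$L=\{x\in\Pi:\ \rho x\in Rs\text{ for some }0\ne\rho\in R\}.$$
The form on $\Pi$ is nondegenerate, so $\Pi$ is $R$-torsion-free. Hence so is $\Pi/H\cong(H_A/H)\oplus H_A^\perp$. It follows that $L\subset H$, and likewise $L\subset H'$.

The submodule $Rs$ is isotropic and has half the rank of $H$. Therefore $L$ is isotropic and is the kernel of
$$\lambda(\,\cdot\,,s):H\to R^n.$$
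In particular $L$ is free. By flatness, its $\mathbb ZA$-span $L_A$ is free and consists of the elements of $H_A$ orthogonal to $s$. We obtain the following fact.

$(*)$ *If $x\in\Pi$ is orthogonal to $s$, then $x$ is orthogonal to $L_A$, and its projections to $H_A$ and to $H'_A$ lie in $L_A$.*

So replacing any of the $a_i,b_i$ by their $H$- or $H'$-versions does not change their mutual pairings. This proves the first assertion.

**Step 2: an approximate projection.** There are elements $\Delta,\omega\in R$ and an $R$-linear map $\kappa:H\to L$ with
$$\kappa|_L=\Delta,\qquad \Delta\bar\Delta+\omega+\bar\omega=1 .$$
In case (M), $L$ is a direct summand of $H$, and we take $\Delta=1$ and $\omega=0$. In case (K), let $\Delta$ be the minor in the definition of a frame. Cramer's rule gives $\kappa$ with $\kappa s_j=\Delta s_j$. The element $1-\Delta\bar\Delta$ is self-conjugate with even constant coefficient, so it has the form $\omega+\bar\omega$.

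**Step 3: a splitting of the form that preserves $L$.** Let $\psi_0$ be the projection of $H$ to $Ru$ along $Rv$. Then $\psi_0+\psi_0^*=1$. Regard $\kappa$ as an endomorphism of $H$ and put
$$\psi=\omega+\Delta\bar\Delta\,\psi_0-\kappa^*\psi_0\kappa .$$
Since $L$ is isotropic, $\kappa^*\kappa=0$, and so $\psi+\psi^*=1$. For $x,y\in L$ the formula gives $\lambda(\psi x,y)=0$. Hence $\psi$ and $\psi^*$ preserve $L$.

**Step 4: an isometry $\theta:H\to H'$ that fixes $L$.** Let $p:\Pi\to H'_A$ be the orthogonal projection. Let $\varepsilon:\mathbb ZA\to R$ be the $R$-bimodule map that discards group elements outside $D$. Applying $\varepsilon$ to the coordinates of $px$ defines an $R$-linear map $p_0:H\to H'$. It fixes $L$, and $\lambda(p_0x,y)=\lambda(x,y)$ for $y\in L$. Thus the hermitian form
$$\beta(x,y)=\lambda(x,y)-\lambda(p_0x,p_0y)$$
on $H$ vanishes when either argument lies in $L$.

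Since $H$ and $H'$ are hyperbolic, $\beta=\beta_0+\beta_0^*$ for some sesquilinear form $\beta_0$. Put
$$\beta_1(x,y)=\beta_0(\Delta x-\kappa x,\ \Delta y-\kappa y)+\omega\beta(x,y).$$
Then $\beta_1+\beta_1^*=\beta$, and $\beta_1$ also vanishes when either argument lies in $L$.

Define $\varphi:H\to H$ by $\lambda(\varphi x,y)=\beta_1(x,y)$. Then $\varphi H\subset L$ and $\varphi L=0$. The map $\theta=p_0+\varphi:H\to H'$ fixes $L$, and
$$\lambda(\theta x,\theta y)=\lambda(p_0x,p_0y)+\beta(x,y)=\lambda(x,y).$$
It is bijective because both forms are nonsingular of the same rank. Extend $\theta$ and $\psi$ linearly over $\mathbb ZA$.

**Step 5: four applications of Lemma 1.** Identify $\Pi(Y+nE)$ with $\Pi\oplus H_A$, with the form negated on the second summand, by setting $e_i=(0,u_i)$ and $f_i=(0,-v_i)$. Let $w$ run through the basis $(u,v)$. Consider five tuples of length $m+2n$:
$$\begin{aligned}
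c_0&=\big(a^H;\ (u_i,0);\ (0,-v_i)\big),\\
c_1&=\big(b^H;\ (w,w)\big),\\
c_2&=\big(a^{H'};\ (\theta\psi w,-\psi^*w)\big),\\
c_3&=\big(b^{H'};\ (\theta w,w)\big),\\
c_4&=\big(a^{H'};\ (u'_i,0);\ (0,-\theta^{-1}v'_i)\big).
\end{aligned}$$
All five are isotropic. For $c_2$ this uses $\psi\psi^*=\psi^*\psi$, which holds because $\psi^*=1-\psi$.

The pairings of $c_0$ with $c_1$, and of $c_2$ with $c_3$, are permutation matrices. The pairing of $c_3$ with $c_4$ is invertible over $R$, and hence simple.

It remains to pair $c_1$ with $c_2$. For $c\in(\mathbb ZA)^m$ and $x\in H_A$, define
$$\eta c=p\Big(\sum_i c_ib_i^H\Big),\qquad \zeta x=\big(\lambda(x,a_j^{H'})\big)_j,\qquad \nu x=p(x-\theta x).$$
Both $b_i^H$ and $x-\theta x$ are orthogonal to $s$. By $(*)$, the maps $\eta$ and $\nu$ take values in $L_A$. The maps $\zeta$ and $\nu$ vanish on $L_A$.

The element $(\sum c_ib_i^H+x,\ x)$ pairs with the tuple $a^{H'}$ to give $c+\zeta x$. Its pairing with $(\theta\psi y,-\psi^*y)$ is
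$$\lambda(\eta c+x+\nu x,\ \psi y)+\lambda(x,\psi^*y)=\lambda(x+\psi^*\eta c+\psi^*\nu x,\ y).$$
Up to a permutation, the pairing matrix is therefore the matrix of
$$(c,x)\longmapsto(c+\zeta x,\ \ \psi^*\eta c+x+\psi^*\nu x).$$
Elementary block operations reduce this to $1\oplus(1+\iota N)$. Here $\iota:L_A\to H_A$ is the inclusion, and
$$N=\psi^*(\nu-\eta\zeta):H_A\to L_A.$$
We have $N\iota=0$. So $1+\iota N$ is invertible, and it has the same class in $K_1(\mathbb ZA)$ as $1+N\iota=1$. The pairing is simple.

Lemma 1 now gives $(Y+nE,c_0)\approx(Y+nE,c_4)$. The two sides are obtained from $(Y,(a^H,u))$ and $(Y,(a^{H'},u'))$ by adding ideal blocks with underlying block $nE$. These have group $C$, so they are trivial by Lemma 2. ∎

## 4. Deleting a factor of the group

Let $(X,a)$ be an ideal block with group $\pi$, and let $b$ be dual to $a$, of length $m$. Fix a spin structure on $X$ and a subgroup $D\le C$.

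Let $\gamma=(\gamma_1,\dots,\gamma_n)$ be a tuple in $\ker r$. Represent it by disjoint circles joined to the base point by arcs. Perform surgery on the circles, with the framings for which the spin structure extends. All these choices are unique up to isotopy. The result is a block $X_\gamma$ with group $\pi/\langle\!\langle\gamma\rangle\!\rangle$. Its Euler characteristic shows that $b_2(X_\gamma)=2m+2n$.

The belt spheres, based by the arcs, form an isotropic tuple $s$. Represent $a$ and $b$ by spheres that miss the circles. They give a hyperbolic system in $X_\gamma$ orthogonal to $s$, well defined up to adding combinations of the $s_j$.

Suppose that $s$ has a frame $H$, possibly after adding copies of $E$ to $(X,a)$. Then define
$$X/\gamma=(X_\gamma,(a^H,u)).$$
From now on we omit distinguished tuples from the notation. The ambiguity in $a$ disappears in $a^H$. By Proposition 4, $X/\gamma$ is well defined up to $\approx$. It has three properties.

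**(D1)** *If $X/\gamma$ is defined, then $(X+Y)/\gamma\approx X/\gamma+Y$.*

Indeed, a frame in $X_\gamma$ is also a frame in $X_\gamma+Y$.

**(D2)** *An equivalence $\Phi$ from $X$ to $X'$ that matches the chosen spin structures gives an equivalence $X/\gamma\sim X'/\Phi(\gamma)$. On fundamental groups this is the map induced by $\Phi$.*

Indeed, after stabilizing we can transport the circles and the frame by $\Phi$.

**(D3)** *If $g\in\pi$ centralizes $D$, then $X/(g\gamma g^{-1})\approx X/\gamma$.*

Indeed, we may keep the circles and change only the arcs. This replaces $s$ by $gs$. Since $g$ commutes with $R$, the module $gH$ is a frame for $gs$, with basis $(gu,gv)$ and with the same span $H_A$. Now apply Lemma 1.

In (D2) and (D3), either side is defined whenever the other is.

**Proposition 5.** *Suppose $\pi=A*_DB$, with $C\le A$ and $r(B)=D$. Let $\gamma$ be a tuple of length $n\ge3$ that normally generates $\ker(r|_B)$ in $B$. Then $X/\gamma$ is defined, and its group is $A$.*

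*Proof.* The groups $A$ and $B$ are finitely presented, because $\pi$ is finitely presented and $D$ is cyclic. In case (M), $H_1B$ is finite. In case (K), $B/\langle\!\langle D\rangle\!\rangle=\pi/\langle\!\langle A\rangle\!\rangle=1$, so $H_1B\cong D$. If $B=1$, the surgeries add $n$ copies of $E$ and there is an obvious frame. So in case (K) we may assume $D\ne1$.

**A stable splitting.** We argue as in [KLT]. Stabilize so that the closed manifold $\widehat X=X\cup -O$ is smooth. Since $B$ retracts to $D$, the map $\Omega_3^{\rm Spin}(D)\to\Omega_3^{\rm Spin}(B)$ is injective. By Mayer–Vietoris, the class of $\widehat X$ in $\Omega_4^{\rm Spin}(\pi)$ is a sum $[M_A]+[M_B]$ of classes from $A$ and $B$. After surgery, $M_A$ and $M_B$ are connected and have fundamental groups $A$ and $B$.

In case (M), form their connected sum. In case (K), remove from each a neighbourhood of a circle generating $D$, and glue compatibly with the spin structures. The resulting manifold has group $\pi$ and is spin bordant to $\widehat X$ over $K(\pi,1)$.

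By Kreck's theorem [Kr], two such manifolds become diffeomorphic after adding copies of $S^2\times S^2$, compatibly with the identifications of their groups. Absorb these copies into $X$ and $M_A$. We may then assume that $\widehat X$ is the glued manifold.

Place the circles $\gamma$ in the $M_B$ part. Let $M$ be the closed manifold obtained from $M_B$ by surgery on them. Since $\pi_1M=D$, the module $P=\pi_2M$ is free over $R$ and has a nonsingular even form.

We have $\Pi(X_\gamma)=\Pi(\widehat X_\gamma)$, and $P$ embeds isometrically in this module. To see this in case (K), note that the ambiguity in pushing a sphere off the removed circle is generated by the meridian sphere. That class is fixed by $D$, so it lies in the radical.

The module $P$ contains $s$. The circles $\gamma_j$ are null-homologous in $M_B$, integrally in case (K) and rationally in case (M). Capping off null-homologies with the surgery discs gives classes dual to the $s_j$. So the $s_j$ are independent in $P\otimes_R\mathbb F_2$ in case (K), and in $P\otimes\mathbb Q$ in case (M).

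**Cutting $P$ down to rank $2n$.** Let $P_0\subset P$ be the orthogonal complement of $s$, and put $F=P_0/\operatorname{rad}P_0$. Its rank is $\operatorname{rk}P-2n$. We claim that $F$ is free and nonsingular. For $R=\mathbb Z$ this is a standard property of unimodular lattices.

In case (K), put $\Lambda=\mathbb ZC$. Use $r$ to extend scalars of $\Pi(X_\gamma)$ to $\Lambda$, and let $Q$ be the quotient by the radical of the resulting form.

Since $H_1(\widehat X_\gamma)=\mathbb Z$, the module $H_1(\widehat X_\gamma;\Lambda)$ is torsion. By duality, only $H_2(\widehat X_\gamma;\Lambda)$ can have positive rank. Hence
$$\operatorname{rk}Q\le\operatorname{rk}H_2(\widehat X_\gamma;\Lambda)=\chi(\widehat X_\gamma)=2m+2n .$$

The classes $a,b$ span a nonsingular submodule $V\subset Q$ of rank $2m$. Its complement $V^\perp$ is nondegenerate, has rank at most $2n$, and contains the independent isotropic tuple $s$. So $s^\perp\cap V^\perp$ is isotropic, and therefore
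$$s^\perp/\operatorname{rad}(s^\perp)\cong V .$$

On the other hand, $\Lambda\otimes_RP$ is nonsingular, so it is an orthogonal summand of $Q$. By flatness,
$$s^\perp=(\Lambda\otimes_RP_0)\oplus(\Lambda\otimes_RP)^\perp.$$
Thus $\Lambda\otimes_RF$ is an orthogonal summand of $V$, and so is projective and nonsingular. Since $\Lambda$ is free of finite rank over $R$, the same holds for $F$. This proves the claim.

Lift $F$ to a submodule of $P_0$, and let $H$ be its orthogonal complement in $P$. Then $H$ is free of rank $2n$, is nonsingular and even, and contains $s$. The lattice $H\otimes_R\mathbb Z$ has an isotropic subgroup of rank $n$, so it is hyperbolic.

Hambleton and Teichner [HT] prove that a nonsingular hermitian form over $\mathbb Z[\mathbb Z]$ is extended from $\mathbb Z$ whenever $\text{rank}-|\text{signature}|\ge6$. Since $n\ge3$, the form $H$ is hyperbolic in both cases. The independence of the $s_j$ gives the condition on minors. Hence $H$ is a frame. ∎

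## 5. The factors of the group

Let $\pi$ be the group of a block. A *$C$-tree* is a $\pi$-tree in which $C$ fixes a vertex and every edge stabilizer lies in a conjugate of $C$.

A *star decomposition* of $\pi$ is a star-shaped tree of groups with centre $C$, edge groups $D_i\le C$, and *leaves* $B_i\ne D_i$ satisfying $r(B_i)=D_i$. Its Bass–Serre tree is a $C$-tree. The decomposition is *complete* if every leaf fixes a vertex in every $C$-tree. Proper subgroups $D_i<C$ have to be allowed because of cable knots.

**Lemma 6.**

1. *The group $\pi$ has a complete star decomposition.*
2. *Complete star decompositions of $\pi_1X$ and $\pi_1Y$ together give one of $\pi_1(X+Y)$.*
3. *The leaves of two complete star decompositions can be matched so that $D'_i=D_i$ and $B'_i=g_iB_ig_i^{-1}$, with $g_i$ centralizing $D_i$.*

*Proof.* (1) Guirardel and Levitt [GL, §2] prove that a finitely presented group has a JSJ tree over any family of subgroups closed under conjugation and taking subgroups, relative to finitely many finitely generated subgroups. Apply this to the subgroups of conjugates of $C$, relative to $C$. Every edge stabilizer of a $C$-tree fixes a vertex in every other $C$-tree. So their theorem gives a $C$-tree, with finite quotient, whose vertex stabilizers fix vertices in all $C$-trees.

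The quotient graph is a tree, because $\pi$ is generated by conjugates of $t$ or has finite abelianization. Root it at a vertex whose group contains $C$. We show, by induction on the number of edges, that $\pi$ has a star decomposition whose leaves are conjugates of vertex groups.

If there are no edges, use $\pi=C*_C\pi$. Otherwise write $\pi=A*_GB$, where $B$ is a terminal vertex group other than the root and $C\le A$. We have $r(B)=r(G)$; in case (K) this is because $G$ normally generates $B$. Since $r$ is injective on $G$, the group $B$ retracts to $G$. So $\pi$ retracts to $A$.

Applying this retraction shows that $G$, and all the remaining edge groups, are conjugate into $C$ within $A$. Conjugate $B$ by an element of $A$ so that $G\le C$, and apply the induction hypothesis to $A$. Finally, discard any leaf that equals its edge group.

(2) The group $\pi_1(X+Y)$ retracts to $\pi_1X$. Hence each of its $C$-trees is a $C$-tree for $\pi_1X$. The same holds for $\pi_1Y$.

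(3) The map $r$ is not injective on a leaf. So a leaf fixes no edge, and exactly one vertex, in any $C$-tree. In the tree of a star decomposition, that vertex is of leaf type. Passing from one tree to the other and back gives a matching with $B'_i=gB_ig^{-1}$. Applying $r$ gives $D'_i=D_i$.

Let $d$ generate $D_i$. In the first tree, $g^{-1}dg$ fixes both the vertex of $B_i$ and a vertex of central type. It therefore fixes an edge at the vertex of $B_i$. So $g^{-1}dg=bd'b^{-1}$ with $b\in B_i$ and $d'\in D_i$. Applying $r$ gives $d'=d$. Take $g_i=gb$. ∎

## 6. Unique factorization

By Lemma 6, the number of leaves in a complete star decomposition defines a homomorphism $\mathcal I\to\mathbb N$. By Lemma 2, only the zero element has no leaves. Hence every element of $\mathcal I$ is a finite sum of irreducible elements.

Now let $\Phi$ be an equivalence
$$X_1+\dots+X_p\sim Y_1+\dots+Y_q .$$
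Choose complete star decompositions for all the summands. By Lemma 6, the leaves on both sides can be indexed by one set $I$ so that the following holds.

$(\dagger)$ *Corresponding leaves have the same edge group. The map $\Phi$ carries each leaf to a conjugate of its partner by an element centralizing that edge group.*

The two sums give partitions $I=\bigsqcup I_i=\bigsqcup J_j$.

**Claim.** *For every subset $I'\subset I$ there are ideal blocks $X'_i$ and $Y'_j$ with $\sum X'_i\sim\sum Y'_j$. The group of $X'_i$ is given by the substar with leaves $I_i\cap I'$, and $X'_i=X_i$ if $I_i\subset I'$. The corresponding statements hold for $Y'_j$.*

*Proof.* We delete the leaves outside $I'$ one at a time. Let $B$ be such a leaf of $X_i$, with edge group $D$. Write $\Phi(B)=gB'g^{-1}$ as in $(\dagger)$, where $B'$ is a leaf of $Y_j$.

Let $\gamma$ consist of the elements $x\,r(x)^{-1}$, where $x$ runs through a finite generating set of $B$. Add trivial elements so that $\gamma$ has length at least three. Put $\gamma'=g^{-1}\Phi(\gamma)g$. Choose a spin structure on the left and transport it by $\Phi$.

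By Proposition 5, both $X_i/\gamma$ and $Y_j/\gamma'$ are defined. Properties (D1)–(D3) give
$$X_i/\gamma+\sum_{k\ne i}X_k\ \approx\ \Big(\sum_k X_k\Big)\Big/\gamma\ \sim\ \Big(\sum_k Y_k\Big)\Big/\gamma'\ \approx\ Y_j/\gamma'+\sum_{k\ne j}Y_k .$$
On fundamental groups, the new equivalence is induced by $\Phi$. So $(\dagger)$ still holds for the remaining leaves, and we can continue. ∎

Suppose now that all the $X_i$ and $Y_j$ are irreducible. Apply the claim with $I'=I_i$. For $k\ne i$, the block $X'_k$ has group $C$ and so is zero. Hence
$$X_i\sim\sum_jY'_j,$$
and $Y'_j$ is nonzero exactly when $J_j$ meets $I_i$.

Since $X_i$ is irreducible, $I_i$ lies in a single $J_j$. By symmetry, the two partitions coincide. If $I_i=J_j$, the displayed equivalence reads $X_i\sim Y_j$. Thus factorization into irreducibles is unique, and **$\mathcal I$ is a free commutative monoid**.

Together with Proposition 3, this proves Theorem A.

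In a free commutative monoid, $x+z=y+z$ implies $x=y$, and so does $nx=ny$ for $n\ge1$. This gives Theorem B(1) and B(2). The isotopy statement follows from the s-cobordism theorem for good groups [FQ, 7.1A]. A group-prime knot is irreducible in $\mathcal I$ by Lemma 2, which gives B(3).

Case (M) gives the corresponding parts of Theorem C.

## 7. The smooth category

Let $X,X',Y$ be smooth honest blocks such that $X+Y$ and $X'+Y$ are smoothly s-cobordant. By §6 there is a topological s-cobordism $W$ from $X$ to $X'$. By [KS], it can be smoothed relative to its boundary if and only if
$$\mathrm{ks}(W)\in H^4(W,\partial W;\mathbb Z/2)\cong H_1(W;\mathbb Z/2)$$
vanishes. For $\mathbb Z/2$-homology spheres this group is zero, which completes the proof of Theorem C.

For knots the group is $\mathbb Z/2$. Add $Y\times I$ to $W$ levelwise, and stack the result on the given smooth s-cobordism. Neither operation changes $\mathrm{ks}$. So it suffices to show that $\mathrm{ks}(W)=0$ for every s-cobordism $W$ from a smooth knot exterior $X$ to itself.

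Glue $O\times I$ to $W$ and identify the two ends. This gives a closed spin 5-manifold $N$, homotopy equivalent to the mapping torus of a self-equivalence of $\widehat X$. Choose $\alpha\in H^1(N;\mathbb Z)$ restricting to a generator of $H^1(\widehat X)$, and let $V^4\subset N$ be dual to $\alpha$. Since $V$ is spin,
$$\mathrm{ks}(W)=\mathrm{ks}(V)=\sigma(V)/8 \pmod 2 .$$

Let $N_\alpha$ be the infinite cyclic cover defined by $\alpha$. By Novikov's formula [N], $\sigma(V)$ is the signature of the form $\langle x\cup y,[V]\rangle$ on $H^2(N_\alpha;\mathbb Q)$.

The space $N_\alpha$ is homotopy equivalent to the mapping torus of a self-equivalence $h$ of the infinite cyclic cover $U$ of $\widehat X$. Both $U$ and $N_\alpha$ have finite-dimensional rational homology. By Milnor's theorem [M], they satisfy rational Poincaré duality in dimensions three and four respectively. The Wang sequence with rational coefficients reads
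$$0\to\operatorname{coker}(h^*-1\mid H^1U)\to H^2N_\alpha\to\ker(h^*-1\mid H^2U)\to0 .$$
The outer terms have equal dimension, by duality in $U$. Cup products vanish on the left-hand term. So the nonsingular form on $H^2N_\alpha$ has an isotropic subspace of half the dimension, and $\sigma(V)=0$. This proves Theorem B(4). ∎
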